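\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Semidefinite programming in relative scale with $n^{1/3}$ Newton steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic method that minimizes the operator norm over an affine space of $n\times n$ matrices, within a factor $1+\epsilon$, by solving $\tilde{O}((n/\epsilon)^{1/3})$ linear systems. This improves on the $\tilde{O}(\sqrt{n})$ bound of interior point methods whenever $\epsilon\gg n^{-1/2}$. For Schatten $p$-norms with $p>3$ the same method reaches high accuracy with $\tilde{O}(n^{\frac{p-2}{3p-2}})$ linear systems.
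\end{abstract}

\section{Introduction}
This paper brings the acceleration scheme of highly smooth convex optimization \cite{MS13,BJLLS} to semidefinite programming. Let $\Sym^n$ be the space of real symmetric $n\times n$ matrices, $n\ge2$. Let $\|\cdot\|_p$ be the Schatten norm, so that $\|\cdot\|_\infty$ is the operator norm and $\|\cdot\|_2$ the Frobenius norm. Given an injective linear map $\cA:\R^d\to\Sym^n$ and a matrix $B\in\Sym^n$, we consider
\[
\OPT_p=\min_{x\in\R^d}\|X(x)\|_p\,,\qquad X(x)=\cA(x)-B\,.
\]
Nothing is assumed about the conditioning of $\cA$. An {\em iteration} consists of a constant number of eigendecompositions in $\Sym^n$, of applications of $\cA$ and its adjoint, and of $d\times d$ linear systems. The quadratic form of each system is a sum of at most two terms
\begin{equation}\label{eq:system}
x\ \mapsto\ \sum_{i,j=1}^n\Omega_{ij}\,\big(v_i^\top\cA(x)\,v_j\big)^2\,,\qquad \Omega_{ij}\ge0\,,\quad v_i\in\R^n\,.
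\end{equation}
With $\Omega\equiv1$ this is the Newton system of the log-determinant barrier, and for diagonal matrices it is weighted least squares. Arithmetic is exact, and $\tilde{O}$ hides powers of $\log(n/\epsilon)$.

Interior point methods solve the case $p=\infty$ in $\tilde{O}(\sqrt n)$ iterations \cite{NN94,Ali95}. For diagonal matrices, the work that began with \cite{CKMST11} showed that about $n^{1/3}$ iterations suffice at constant accuracy. Whether this remains true when the matrices do not commute was, to our knowledge, open. We answer the question with a method that we call {\em accelerated homotopy Newton (AHN)}, see Algorithm~\ref{alg:ahn}.

\begin{theorem}\label{thm:main}
For any $\epsilon\in(0,1]$, a deterministic algorithm finds $x$ with $\|X(x)\|_\infty\le(1+\epsilon)\OPT_\infty$ in
\begin{equation}\label{eq:main}
\tilde{O}\big((n/\epsilon)^{1/3}\big)
\end{equation}
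iterations. Furthermore $\tilde{O}(d^{1/3}\epsilon^{-2/3})$ iterations suffice after a preprocessing of $\lceil\log_2n\rceil$ rounds, each of which factors one matrix of type \eqref{eq:system} and computes $O(d)$ products of $n\times n$ matrices.
\end{theorem}

\begin{theorem}\label{thm:schatten}
Fix $p>3$. For any $\epsilon\in(0,1]$, a deterministic algorithm finds $x$ with $\|X(x)\|_p\le(1+\epsilon)\OPT_p$ in $O_p\big(n^{\frac{p-2}{3p-2}}\log^4(n/\epsilon)\big)$ iterations.
\end{theorem}

Theorem~\ref{thm:main} applies to any strictly feasible linear matrix inequality. Suppose that $I\preceq S_0+\cA(x)\preceq\kappa I$ for some $x$. Taking $B=\frac{\kappa+1}{2}I-S_0$ and $\epsilon=1/\kappa$, we find a point with $S_0+\cA(x)\succeq\frac12I$ in $\tilde{O}((n\kappa)^{1/3})$ iterations.

Our starting point is the analysis of the Monteiro-Svaiter framework \cite{MS13} by Bubeck, Jiang, Lee, Li and Sidford \cite{BJLLS}. They treat a Taylor step as an implicit gradient step, and they derive their rate from a bound on the total squared length of these steps. We recall this bound in Section~\ref{sec:MS}. The difficulty with matrices is to compute a short implicit step with few linear systems. For vectors one uses that the Hessian of the softmax changes little on a small ball. In Section~\ref{sec:AHN} we show that no smoothing of the largest eigenvalue has a comparable property. We also show that a weaker property, which concerns only restrictions to lines, does hold for matrices and is enough. Theorem~\ref{thm:schatten} follows in the same section, and Theorem~\ref{thm:main} in Section~\ref{sec:op}. The inner loop is analyzed in Section~\ref{sec:homotopy}.

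The closest earlier work is that of Carmon et al.\ \cite{CJJ20}, who accelerate functions with a stable Hessian and obtain $\tilde{O}(n^{1/3}\epsilon^{-2/3})$ iterations for $\ell_\infty$ regression; see also \cite{CMMP13,EV19}. Jambulapati, Liu and Sidford \cite{JLS22} replace $n$ by $d$, and Manoj and Patel \cite{MP26} extend the approach to a maximum of Euclidean norms. The exponent $\frac{p-2}{3p-2}$ for vectors is due to Adil, Kyng, Peng and Sachdeva \cite{AKPS19}. For general matrices, Nesterov's smoothing \cite{Nes07} takes $\tilde{O}(\sqrt n/\epsilon)$ iterations, and Song and Zhang \cite{SZ26} recently gave an interior point method with $\tilde{O}(\sqrt d)$ iterations. One could also run the third-order method of \cite{BJLLS} on the matrix softmax, as \cite{BP19} do for vectors, with the steps implemented as in \cite{Nes21}. This route leads to the exponent $2/5$, and it also covers the case $p=4$ of Theorem~\ref{thm:schatten}. Steps of order above three are not known to reduce to few linear systems.

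Our results concern iteration counts. We prove no lower bound on them, and we make no claim about amortized running time or bit complexity.

\begin{algorithm}[h!]
\caption{Accelerated Homotopy Newton}\label{alg:ahn}
\begin{algorithmic}[1]
\STATE \textbf{Input:} a convex function $F$ on a Euclidean space, a point $x_0$, parameters $\alpha,L,R,\delta>0$ and $N\ge2$.
\STATE Set $k=0$, $A_0=1/L$, $y_0=x_0$
\WHILE{$A_k<R^2/\delta$}
\STATE Set $A_{k+1}=A_k/(1-\frac1N)$, \ $\lambda_{k+1}=A_{k+1}/N^2$, \ $\tilde{x}_k=(1-\frac1N)y_k+\frac1Nx_k$
\STATE Set $y=\tilde{x}_k$ and $\tau=\min\big\{\lambda_{k+1},\,1/(2\alpha\|\nabla F(\tilde{x}_k)\|)\big\}$
\LOOP
\STATE Update $y$ by $\lceil\log_2(8(1+\lambda_{k+1}L)^{3/2})\rceil$ Newton steps on $\tau F+\frac12\|\cdot-\tilde{x}_k\|^2$
\STATE If $\tau=\lambda_{k+1}$, leave the loop
\STATE Replace $\tau$ by $\min\big\{\lambda_{k+1},\,\big(1+\frac{1}{4(1+\alpha\|y-\tilde{x}_k\|)}\big)\tau\big\}$
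\ENDLOOP
\STATE Set $y_{k+1}=y$, \ $x_{k+1}=x_k-N\lambda_{k+1}\nabla F(y_{k+1})$, and increase $k$ by one
\ENDWHILE
\RETURN $y_k$
\end{algorithmic}
\end{algorithm}

\begin{remark}
The step sizes are fixed in advance, so the binary search of \cite{BJLLS} is not needed. Instead the inner loop has a variable length, which is controlled on average. This way of using the framework is due to Kovalev and Gasnikov \cite{KG22}.
\end{remark}

\section{Monteiro-Svaiter acceleration with a fixed schedule}\label{sec:MS}
In this section $F$ is a convex function on a Euclidean space with norm $\|\cdot\|$. Gradients and Hessians are taken with respect to the inner product of that norm. We assume that $\nabla^2F\preceq LI$ and that $F$ has a minimizer $x^*$ with $\|x_0-x^*\|\le R$. The following is \cite[Theorem 2.1]{BJLLS} adapted to our schedule. We include the short proof.

\begin{theorem}\label{thm:MS}
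Let $A_k,\lambda_k,x_k,\tilde{x}_k$ be as in Algorithm~\ref{alg:ahn}, and let $r_{k+1}=\|y_{k+1}-\tilde{x}_k\|$. Suppose that for all $k<K$,
\begin{equation}\label{eq:implicit}
\|y_{k+1}-\tilde{x}_k+\lambda_{k+1}\nabla F(y_{k+1})\|\le\tfrac12\,r_{k+1}\,.
\end{equation}
Then
\begin{equation}\label{eq:movement}
A_K\big(F(y_K)-F(x^*)\big)+\frac38N^2\sum_{k=1}^Kr_k^2\le R^2\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $E_k=A_k(F(y_k)-F(x^*))+\frac12\|x_k-x^*\|^2$, so that $E_0\le R^2$. Write $g=\nabla F(y_{k+1})$, $\lambda=\lambda_{k+1}$ and $a=N\lambda$. Then $a=A_{k+1}-A_k$, $a^2=\lambda A_{k+1}$ and $A_{k+1}\tilde{x}_k=A_ky_k+ax_k$. By convexity,
\begin{align*}
E_{k+1}-E_k&\le A_k\langle g,y_{k+1}-y_k\rangle+a\langle g,y_{k+1}-x^*\rangle+a\langle g,x^*-x_k\rangle+\frac{a^2}2\|g\|^2\\
&=A_{k+1}\Big(\langle g,y_{k+1}-\tilde{x}_k\rangle+\frac\lambda2\|g\|^2\Big)
=\frac{N^2}2\Big(\|y_{k+1}-\tilde{x}_k+\lambda g\|^2-r_{k+1}^2\Big)\,.
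\end{align*}
By \eqref{eq:implicit} this is at most $-\frac38N^2r_{k+1}^2$. Now sum over $k$.
\end{proof}

Since $A_k$ grows by a constant factor every $N$ steps, the error converges after $\tilde{O}(N)$ steps. By \eqref{eq:movement} a typical step then has length at most $R/N^{3/2}$. So if implicit steps of length $1/\alpha$ are cheap, we should take $N=(\alpha R)^{2/3}$.

\section{Accelerated Homotopy Newton}\label{sec:AHN}
Let $\alpha>0$ and $\gamma\ge0$. We say that a convex $C^3$ function $F$ is {\em $(\alpha,\gamma)$-regular along lines} if for all $x$ and $h$,
\begin{equation}\label{eq:regular}
\big|\nabla^3F(x)[h]^3\big|\le\|h\|\,\Big(\alpha\,\nabla^2F(x)[h]^2+\gamma\|h\|^2\Big)\,.
\end{equation}
For $\gamma=0$ this condition goes back to Bach \cite{Bac10}. It involves a single direction $h$. The quasi-self-concordance used in \cite{CJJ20} involves two directions, and we will see that it is strictly stronger.

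\begin{theorem}\label{thm:engine}
Let $F$ be as in Section~\ref{sec:MS} and $(\alpha,\gamma)$-regular along lines. Let $\delta>0$ and $N\ge2$ satisfy
\begin{equation}\label{eq:conditions}
\alpha R\le N^{3/2}\qquad\text{and}\qquad2\gamma R^2\le\alpha\delta N^2\,.
\end{equation}
Then AHN returns $y$ with $F(y)-F(x^*)\le\delta$ after $O\big(N\log^3(N+LR^2/\delta)\big)$ Newton steps.
\end{theorem}

\begin{proof}
Put $\ell=\log(N+LR^2/\delta)$. Since $A_{k+1}\ge e^{1/N}A_k$, there are $K=O(N\ell)$ outer steps. In each of them $A_{k+1}\le2A_k\le2R^2/\delta$. Hence $\gamma\lambda_{k+1}\le\alpha$ by \eqref{eq:conditions}, and $\lambda_{k+1}L\le LR^2/\delta$.

Lemma~\ref{lem:homotopy} below therefore applies. It shows that \eqref{eq:implicit} holds, and that the inner loop producing $y_k$ makes $O((1+\alpha r_k)\log^2(2+\lambda_kL+\alpha r_k))$ Newton steps. By \eqref{eq:movement} the final error is at most $R^2/A_K\le\delta$, and $\sum_k(\alpha r_k)^2\le\frac83N$. The logarithms are thus $O(\ell)$, and the Cauchy-Schwarz inequality gives
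\[
\sum_{k=1}^K(1+\alpha r_k)\le K+\sqrt{\tfrac83KN}=O(N\ell)\,.\qedhere
\]
\end{proof}

\subsection{Hessian stability fails for matrices}
The method of \cite{CJJ20} needs a radius $r$ within which the Hessian changes by at most a constant factor, and it takes about $(R/r)^{2/3}$ iterations. In our problem $R\approx\sqrt n$. For vectors, the softmax approximates the maximum within a constant and has $r\approx1/\log n$. For matrices the next proposition forces $r=O(n^{-1/3})$, which would give $n^{5/9}$ iterations. The proposition is not used later.

\begin{proposition}\label{prop:nogo}
Let $\Phi:\Sym^n\to\R$ be convex and $C^2$, with $|\Phi-\lambda_{\max}|\le\frac1{10}$. Let $r\in(0,1]$ be such that $\nabla^2\Phi(Y')\preceq2\nabla^2\Phi(Y)$ whenever $\|Y-Y'\|_2\le r$. Then $r^3\le3/(n-1)$.
\end{proposition}

\begin{proof}
By averaging we may assume that $\Phi$ is invariant under orthogonal conjugation. For all $Y,H$ we have $\langle\nabla\Phi(Y),H\rangle\le\lim_{t\to\infty}\Phi(Y+tH)/t=\lambda_{\max}(H)$. So every gradient is positive semidefinite with trace one. Take $Y=e_1e_1^\top$. By invariance $\nabla\Phi(Y)=qI+(1-nq)Y$ for some $q\ge0$. Convexity gives $(n-1)q\le\Phi(I)-\Phi(Y)\le\frac15$, and hence $1-nq\ge\frac35$.

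Let $E=e_2e_2^\top$ and $c=\nabla^2\Phi(Y)[E]^2$. By stability, $0\le\langle\nabla\Phi(Y-rE),E\rangle\le q-rc/2$, so $c\le2q/r$.

Now rotate $Y$ in the plane of $e_1,e_2$. Differentiating the identity $\nabla\Phi(UYU^\top)=U\nabla\Phi(Y)U^\top$ shows that $e_1e_2^\top+e_2e_1^\top$ is an eigenvector of $\nabla^2\Phi(Y)$ with eigenvalue $1-nq$. Let $U$ be the rotation by the angle $\vartheta$ with $\sqrt2\sin\vartheta=r$, and let $Y'=UYU^\top$. Then $\|Y-Y'\|_2=r$ and
\[
2c\ge\nabla^2\Phi(Y')[E]^2=\nabla^2\Phi(Y)[U^\top EU]^2\ge\tfrac65\sin^2\vartheta\cos^2\vartheta\ge\tfrac3{10}r^2\,.
\]
Therefore $r^3\le\frac{40}3q\le\frac{8}{3(n-1)}$.
\end{proof}

\subsection{Trace functions are regular along lines}
In contrast, condition \eqref{eq:regular} passes from scalars to matrices with no loss in the dimension.

\begin{lemma}\label{lem:trace}
Let $\phi\in C^3(\R)$ be convex with $|\phi'''|\le\alpha\phi''+\gamma$. Then $\Phi(Y)=\tr\phi(Y)$ is convex and $(6\alpha,\gamma)$-regular along lines for the Frobenius norm. In an eigenbasis of $Y$ its Hessian is $H\mapsto\sum_{i,j}w_{ij}H_{ij}^2$, with $\inf\phi''\le w_{ij}\le\sup\phi''$.
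\end{lemma}

\begin{proof}
Let $Y=\diag(\xi_1,\dots,\xi_n)$, and write $\phi'[a,b]$ and $\phi'[a,b,c]$ for the divided differences of $\phi'$. Put $w_{ij}=\phi'[\xi_i,\xi_j]$. The Daleckii-Krein formulas \cite[Section V.3]{Bha97} read
\[
\nabla^2\Phi(Y)[H]^2=\sum_{i,j}w_{ij}H_{ij}^2\,,\qquad
\nabla^3\Phi(Y)[H]^3=2\sum_{i,j,k}\phi'[\xi_i,\xi_j,\xi_k]\,H_{ij}H_{jk}H_{ki}\,.
\]
For polynomials they follow by expanding. Approximating $\phi$ in $C^3$ on compact intervals gives the general case, and shows that $\Phi$ is $C^3$. Each $w_{ij}$ is an average of $\phi''$, which proves convexity and the last claim.

Let $a\le b\le c$ with $a<c$. Then $\phi'[a,b,c]=\frac12\int\phi'''(t)\,\pi(t)\,dt$, where $\pi$ is the triangular probability density on $[a,c]$ with its peak at $b$. As $\pi\le2/(c-a)$, we get
\[
|\phi'[a,b,c]|\le\frac\alpha{c-a}\int_a^c\phi''+\frac\gamma2=\alpha\,\phi'[a,c]+\frac\gamma2\,.
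\]
By continuity the resulting inequality also holds when $a=c$. Next, $\phi'[a,c]$ is a convex combination of $\phi'[a,b]$ and $\phi'[b,c]$, so it is at most the larger of the two. Hence $\phi'[a,c]\le\sqrt{\phi'[a,c]\,\phi'[a,b]}+\sqrt{\phi'[a,c]\,\phi'[b,c]}$. Whatever the order of $\xi_i,\xi_j,\xi_k$, it follows that
\[
|\phi'[\xi_i,\xi_j,\xi_k]|\le\alpha\big(\sqrt{w_{ij}w_{jk}}+\sqrt{w_{jk}w_{ki}}+\sqrt{w_{ki}w_{ij}}\big)+\frac\gamma2\,.
\]
Define symmetric matrices by $P_{ij}=|H_{ij}|$ and $Q_{ij}=\sqrt{w_{ij}}\,|H_{ij}|$. Then
\[
\big|\nabla^3\Phi(Y)[H]^3\big|\le6\alpha\tr(Q^2P)+\gamma\tr(P^3)\le\|P\|_2\big(6\alpha\|Q\|_2^2+\gamma\|P\|_2^2\big)\,.
\]
This is the claim, because $\|P\|_2=\|H\|_2$ and $\|Q\|_2^2=\nabla^2\Phi(Y)[H]^2$.
\end{proof}

Theorem~\ref{thm:engine} asks for a bounded Hessian, which we obtain by truncation. Let $J$ be a compact interval in the interior of a compact interval $J'$. Let $\phi\in C^3(J')$ be convex with $|\phi'''|\le\alpha\phi''+\gamma$. Choose a $C^1$ map $\chi:\R\to J'$ that is the identity on $J$ and satisfies $|\chi'|\le1$. The {\em truncation of $\phi$ to $J\subset J'$} is the function $\hat\phi\in C^3(\R)$ defined by $\hat\phi=\phi$ on $J$ and $\hat\phi''=\phi''\circ\chi$. It satisfies $|\hat\phi'''|\le\alpha\hat\phi''+\gamma$ on $\R$, and $\hat\phi''$ takes its values in $\phi''(J')$.

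\subsection{Proof of Theorem~\ref{thm:schatten}}
One linear system gives the minimizer $x_{\rm ls}$ of $\|X(x)\|_2$ and the value $\rho=\OPT_2$. We may assume that $\rho>0$. Let $f(x)=\|X(x)\|_p^p$, with minimizer $x^*$. Comparing norms gives
\[
n^{1-p/2}\rho^p\le f(x^*)\le f(x_{\rm ls})\le\rho^p\,.
\]
Suppose that we hold a point $x_0$ with $f(x_0)-f(x^*)\le\Delta$, where $\epsilon n^{1-p/2}\rho^p\le\Delta\le\rho^p$. We show how to halve $\Delta$. Starting from $x_{\rm ls}$ and $\Delta=\rho^p$, the required accuracy is reached after $O_p(\log(n/\epsilon))$ halvings.

We use the norm $\|h\|=\|\cA(h)\|_2$. McCarthy's inequality \cite{McC67} states that for $p\ge2$,
\[
\|Y+Z\|_p^p+\|Y-Z\|_p^p\le2^{p-1}\big(\|Y\|_p^p+\|Z\|_p^p\big)\,.
\]
Take $Y=X(x_0)$ and $Z=X(x^*)$. Since $\|Y+Z\|_p^p\ge2^pf(x^*)$, we get $\|Y-Z\|_p^p\le2^{p-1}\Delta$. Thus $\|x_0-x^*\|\le R:=2n^{1/2-1/p}\Delta^{1/p}$.

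Let $\phi(t)=|t|^p$. For every $s>0$ we have $|\phi'''|\le\frac ps\phi''+p^3s^{p-3}$, as one sees by treating $|t|\ge s$ and $|t|<s$ separately. Let $\hat\phi$ be the truncation of $\phi$ to $[-2\rho,2\rho]\subset[-3\rho,3\rho]$, and let $F(x)=\tr\hat\phi(X(x))$. Then $F=f$ near $x^*$, so $x^*$ minimizes $F$. Moreover $F(x)=f(x)$ whenever $F(x)\le2\rho^p$, because $\hat\phi$ is nonnegative and exceeds $2\rho^p$ outside $[-2\rho,2\rho]$. It is therefore enough to minimize $F$ to accuracy $\delta=\Delta/2$.

By Lemma~\ref{lem:trace} we may take $\alpha=6p/s$, $\gamma=p^3s^{p-3}$ and $L=p^2(3\rho)^{p-2}$. Choose
\[
N=12p\,n^{\frac{p-2}{3p-2}}\,,\qquad s=6pR\,N^{-3/2}\,.
\]
Then $\alpha R=N^{3/2}$, and
\[
\frac{2\gamma R^2}{\alpha\delta N^2}=\frac{2p^2s^{p-2}R^2}{3\Delta N^2}\le\frac{(6pR)^p}{\Delta N^{(3p-2)/2}}=\frac{(12p)^p\,n^{(p-2)/2}}{N^{(3p-2)/2}}\le1\,.
\]
So \eqref{eq:conditions} holds. Also $\log(N+LR^2/\delta)=O_p(\log(n/\epsilon))$, and Theorem~\ref{thm:engine} halves $\Delta$ in $O_p(N\log^3(n/\epsilon))$ Newton steps. Each Newton system has the form \eqref{eq:system}, with $\Omega_{ij}=1+\tau w_{ij}$ and $(v_i)$ an eigenbasis of the current matrix. \qed

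\section{The operator norm}\label{sec:op}
We first treat a normalized problem. In Sections~\ref{sec:variables} and~\ref{sec:recenter} we assume that
\begin{equation}\label{eq:normal}
\OPT_\infty\le1\qquad\text{and}\qquad\OPT_2\le\sqrt n\,,
\end{equation}
and we look for a point with $\|X(x)\|_\infty\le1+\epsilon/3$. Section~\ref{sec:proofmain} removes the assumption.

\subsection{A bound in terms of the number of variables}\label{sec:variables}
We need a Euclidean norm that is within about $\sqrt d$ of $\|\cA(h)\|_\infty$. The next lemma computes one by a matrix version of the John ellipsoid iteration of Cohen, Cousins, Lee and Yang \cite{CCLY19}.

\begin{lemma}\label{lem:weights}
Let $m=\lceil\log_2n\rceil$. In $m$ rounds of the kind described in Theorem~\ref{thm:main} one can compute $W\succ0$ such that $\tr W\le3m^2d$ and $\|\cA(h)\|_\infty^2\le\tr(W\cA(h)^2)$ for all $h\in\R^d$.
\end{lemma}

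\begin{proof}
Start from $W_1=\frac dnI$. Given $W_t$, let $u_1,\dots,u_d$ be an orthonormal basis for the quadratic form $\tr(W_t\cA(h)^2)$. This form is of type \eqref{eq:system} in an eigenbasis of $W_t$. Set
\[
C_t=I+\sum_{i=1}^d\cA(u_i)^2\,,\qquad W_{t+1}=\exp(\log W_t+\log C_t)\,.
\]
The Golden-Thompson inequality gives $\tr W_{t+1}\le\tr(W_tC_t)=\tr W_t+d$. Hence $\tr W_t\le td$, and
\begin{equation}\label{eq:telescope}
\sum_{t=1}^m\log C_t=\log W_{m+1}-\log W_1\preceq\log\big((m+1)n\big)\,I\preceq m\log(4)\,I\,.
\end{equation}
Let $W=3\sum_{t=1}^mW_t$, which has the required trace. Suppose that $\tr(W\cA(h)^2)\le3$. For each $t\le m$ we can write $h=\sum_ic_iu_i$ in the basis of round $t$, with $\sum_ic_i^2\le1$. By Cauchy-Schwarz, $|\cA(h)v|^2\le\sum_i|\cA(u_i)v|^2$ for every $v\in\R^n$, that is, $I+\cA(h)^2\preceq C_t$. The logarithm is operator monotone, so \eqref{eq:telescope} gives $\log(I+\cA(h)^2)\preceq\log(4)\,I$. Thus $\|\cA(h)\|_\infty^2\le3$, and the lemma follows by homogeneity.
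\end{proof}

The norm $\|h\|^2=\tr(W\cA(h)^2)$ dominates the operator norm of $\cA(h)$ but not its Frobenius norm, so Lemma~\ref{lem:trace} does not apply. We use instead the following form of the Bessis-Moussa-Villani conjecture.

\begin{theorem}[Stahl \cite{Sta13}]\label{thm:stahl}
For real symmetric matrices $Y,H$ of the same size there is a finite positive measure $\nu$ on $[-\|H\|_\infty,\|H\|_\infty]$ such that $\tr\exp(Y+tH)=\int e^{ts}\,d\nu(s)$ for all $t\in\R$.
\end{theorem}

Stahl states this for semidefinite $H$, with $\nu$ supported on the convex hull of the spectrum. Adding a multiple of the identity to $H$ gives the version above.

\begin{lemma}\label{lem:softmax}
Under \eqref{eq:normal}, and given $W$, one finds $x$ with $\|X(x)\|_\infty\le1+\epsilon/3$ in $\tilde{O}(d^{1/3}\epsilon^{-2/3})$ iterations.
\end{lemma}

\begin{proof}
Let $\sigma=\epsilon/(6\log2n)$ and $F(x)=\sigma\log\tr\exp\big(\diag(X(x),-X(x))/\sigma\big)$. Then
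\[
\|X(x)\|_\infty\le F(x)\le\|X(x)\|_\infty+\epsilon/6\,.
\]
By Theorem~\ref{thm:stahl}, $F(x+th)=F(x)+\sigma\log\mathbb{E}\,e^{t\zeta/\sigma}$ for a random variable $\zeta$ with $|\zeta|\le\|\cA(h)\|_\infty\le\|h\|$. Consequently
\[
\nabla^2F(x)[h]^2=\frac{\mathrm{Var}(\zeta)}\sigma\le\frac{\|h\|^2}\sigma\,,\qquad
\big|\nabla^3F(x)[h]^3\big|=\frac{|\mathbb{E}(\zeta-\mathbb{E}\zeta)^3|}{\sigma^2}\le\frac{2\|h\|}\sigma\,\nabla^2F(x)[h]^2\,.
\]
So $F$ is convex, and we may take $\alpha=2/\sigma$, $\gamma=0$ and $L=1/\sigma$.

Let $x_0$ minimize $\tr(WX(x)^2)$, and let $x^*$ minimize $F$. Then $\|X(x^*)\|_\infty\le2$, and Pythagoras' theorem gives $\|x_0-x^*\|^2\le\tr(WX(x^*)^2)\le4\tr W=:R^2$. Apply Theorem~\ref{thm:engine} with $\delta=\epsilon/6$ and $N=(\alpha R)^{2/3}=\tilde{O}(d^{1/3}\epsilon^{-2/3})$. Each Newton system is a sum of two terms \eqref{eq:system} minus a term of rank one, which the Sherman-Morrison formula handles.
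\end{proof}

\begin{remark}
Since \eqref{eq:regular} only concerns lines, Lemma~\ref{lem:softmax} extends to hyperbolic programming. Let $\xi_1(u),\dots,\xi_n(u)$ be the eigenvalues defined by a hyperbolic polynomial of degree $n$, and assume that they all vanish only at $u=0$. Their power sums are polynomials in $u$. So $\|u\|^2=\sum_i\xi_i(u)^2$ is a Euclidean norm, and $\sum_i\cosh(\xi_i(u)/\sigma)$ is analytic. By the Helton-Vinnikov theorem \cite{HV07,LPR05}, for any $u,h$ there are $Y,H\in\Sym^n$ such that $su+th$ and $sY+tH$ have the same eigenvalues for all real $s,t$. The proof above thus applies with $n$ in place of $\tr W$. It minimizes $\max_i|\xi_i(u)|$ over an affine space, within a factor $1+\epsilon$, in $\tilde{O}(n^{1/3}\epsilon^{-2/3})$ Newton steps.
\end{remark}

\subsection{A recentering argument}\label{sec:recenter}
With $W=I$ the previous proof gives $\tilde{O}(n^{1/3}\epsilon^{-2/3})$ iterations and needs no preprocessing. To improve the exponent of $\epsilon$ we shrink the feasible set in phases, and adapt the norm in each phase. For $\mu\ge0$ define
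\[
S_\mu(x)=\diag\big((1+\mu)I-X(x),\,(1+\mu)I+X(x)\big)\in\Sym^{2n}\,,\qquad P_\mu=\{x:S_\mu(x)\succeq0\}\,.
\]
The set $P_\mu$ is compact, and $S_\mu(x)\preceq2(1+\mu)I$ on it. We use the parameters
\[
m=\lceil\log_2(6\sqrt n/\epsilon)\rceil\,,\quad\mu_j=2^{1-j}\sqrt n\,,\quad\eta=\frac1{4m}\,,\quad\beta=16m\log(4nm)\,,\quad\Gamma=4n(\beta+2)\,.
\]
They satisfy $\epsilon/6<\mu_m\le\epsilon/3$ and $e^{\beta\eta}=(4nm)^4\ge2n(\beta+1)$. Let $\psi(t)=-\log t+t^{-\beta}/\beta$. In the next lemma the logarithm makes the minimizer central, and the power keeps it away from the boundary.

\begin{lemma}\label{lem:center}
Let $\Sigma\succ0$ and $T(x)=\Sigma^{-1/2}S_\mu(x)\Sigma^{-1/2}$. Suppose that $T(x')\succeq I$ for some $x'$. Then the minimizer $y$ of $\tr\psi(T(x))$ over $\{x:T(x)\succ0\}$ satisfies
\[
T(y)\succeq e^{-\eta}I\,,\qquad\tr\big(T(y)^{-1}T(x)\big)\le\Gamma/2\quad\text{for all }x\in P_\mu\,.
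\]
\end{lemma}

\begin{proof}
The minimizer exists because the domain is bounded and the function tends to $+\infty$ at its boundary. Write $T=T(y)$ and $U=\tr T^{-\beta}$. Since $T(\cdot)$ is affine, the optimality condition says that for all $x\in\R^d$,
\begin{equation}\label{eq:certificate}
\tr\big((T^{-1}+T^{-\beta-1})\,T(x)\big)=2n+U\,.
\end{equation}
Taking $x=x'$ gives $\tr T^{-\beta-1}\le2n+U$. Young's inequality gives $\beta t^{-\beta-1}\ge(\beta+1)t^{-\beta}-1$ for $t>0$. Summing over the eigenvalues of $T$, we obtain $\beta(2n+U)\ge(\beta+1)U-2n$, that is, $U\le2n(\beta+1)\le e^{\beta\eta}$. This proves the first claim. The second follows from \eqref{eq:certificate}, because $T(x)\succeq0$ on $P_\mu$.
\end{proof}

\begin{lemma}\label{lem:phases}
Under \eqref{eq:normal} one finds $x$ with $\|X(x)\|_\infty\le1+\epsilon/3$ in $\tilde{O}((n/\epsilon)^{1/3})$ iterations.
\end{lemma}

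\begin{proof}
We compute points $z_0,\dots,z_m$ such that
\begin{equation}\label{eq:invariant}
S_{\mu_j}(z_j)\succeq\tfrac12e^{-2\eta j}\mu_jI\,,\qquad\tr\big(S_{\mu_j}(z_j)^{-1}S_{\mu_j}(x)\big)\le\Gamma\quad\text{for all }x\in P_{\mu_j}\,.
\end{equation}
The point $z_m$ then lies in $P_{\mu_m}\subseteq P_{\epsilon/3}$, as required. For $z_0$ we take the minimizer of $\|X(x)\|_2$. By \eqref{eq:normal} we have $S_{\mu_0}(z_0)\succeq(1+\sqrt n)I$, and the trace in \eqref{eq:invariant} is at most $8n\le\Gamma$.

Suppose that $z=z_j$ is known, with $j<m$. Put $\mu=\mu_{j+1}$ and $\Sigma=\frac12S_{2\mu}(z)$, so that $\Sigma\succeq\frac\mu4I$. Define $T(x)$ as in Lemma~\ref{lem:center}, and use the norm $\|h\|=\|T(x+h)-T(x)\|_2$, which does not depend on $x$. By \eqref{eq:normal} there is a point $\bar x\in P_0$. The midpoint $x'=(z+\bar x)/2$ satisfies $S_\mu(x')=\Sigma+\frac12S_0(\bar x)\succeq\Sigma$. So Lemma~\ref{lem:center} applies, and we let $y$ be the point it describes.

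We first bound the distance from $z$ to $y$. The matrix $Z=\Sigma^{-1/2}S_{2\mu}(y)\Sigma^{-1/2}$ satisfies
\[
0\preceq T(y)\preceq Z\preceq\frac{8(1+2\mu)}\mu I\preceq\frac{64}\epsilon I\,,
\]
and $\tr Z\le2\Gamma$ by \eqref{eq:invariant}. Hence
\[
\|y-z\|^2=\|Z-2I\|_2^2\le\|Z\|_\infty\tr Z+8n\le130\,\Gamma/\epsilon=:R^2\,.
\]

Next we approximate $y$. Let $\hat\psi$ be the truncation of $\psi$ to $[e^{-\eta},64/\epsilon]\subset[e^{-2\eta},65/\epsilon]$, and let $F(x)=\tr\hat\psi(T(x))$. The spectrum of $T(y)$ lies in the smaller interval, so $\nabla F(y)=0$. On the larger interval $t\ge\frac12$, and $\psi''(t)=t^{-2}+(\beta+1)t^{-\beta-2}$ satisfies
\[
|\psi'''|\le2(\beta+2)\,\psi''\,,\qquad(\epsilon/65)^2\le\psi''\le L:=(\beta+2)\,e^{2\eta(\beta+2)}\,.
\]
Note that $L$ is bounded by a polynomial in $n/\epsilon$. By Lemma~\ref{lem:trace}, $F$ is $(\epsilon/65)^2$-strongly convex and $(\alpha,0)$-regular along lines, with $\alpha=12(\beta+2)$. We run AHN from $z$ with
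\[
\delta=\tfrac12(\epsilon/65)^2(\eta/4)^2\,,\qquad N=(\alpha R)^{2/3}=O\big(\beta\,(n/\epsilon)^{1/3}\big)\,,
\]
and call its output $z_{j+1}$. By Theorem~\ref{thm:engine} this takes $\tilde{O}(N)$ Newton steps. Each Newton system has one term \eqref{eq:system} for each of the two diagonal blocks of $T$.

Finally, strong convexity gives $\|T(z_{j+1})-T(y)\|_2\le\eta/4$. As $T(y)\succeq\frac12I$, it follows that $T(z_{j+1})\succeq(1-\frac\eta2)T(y)\succeq e^{-\eta}T(y)$. By Lemma~\ref{lem:center} we obtain $S_\mu(z_{j+1})\succeq e^{-2\eta}\Sigma$ and, for $x\in P_\mu$,
\[
\tr\big(S_\mu(z_{j+1})^{-1}S_\mu(x)\big)=\tr\big(T(z_{j+1})^{-1}T(x)\big)\le e^\eta\,\Gamma/2\le\Gamma\,.
\]
This is \eqref{eq:invariant} for $j+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}
Compute $\rho=\OPT_2$, which we may assume positive. Then $\rho/\sqrt n\le\OPT_\infty\le\rho$. Consider the values $\theta_i=(1+\epsilon/3)^i\rho/\sqrt n$, from $i=0$ up to the first one that exceeds $\rho$.

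To test $\theta_i$, divide $\cA$ and $B$ by $\theta_i$ and run the procedure of Lemma~\ref{lem:phases} or Lemma~\ref{lem:softmax}. In the latter case the same $W$ serves for all $i$. Stop the run if it exceeds its iteration bound or meets an undefined operation. The test {\em succeeds} if it returns $x$ with $\|X(x)\|_\infty\le(1+\epsilon/3)\theta_i$ in the original scale.

If $\theta_i\ge\OPT_\infty$, then \eqref{eq:normal} holds and the test succeeds. Bisection therefore finds, with $O(\log(n/\epsilon))$ tests, a successful index $i$ such that either $i=0$ or the test for $i-1$ fails. In both cases $\theta_i\le(1+\epsilon/3)\OPT_\infty$. Since $(1+\epsilon/3)^2\le1+\epsilon$, both statements of the theorem follow. \qed

\section{Complexity of the homotopy step}\label{sec:homotopy}
It remains to analyze lines 5--10 of Algorithm~\ref{alg:ahn}. Fix $k$ and write $z=\tilde{x}_k$, $\lambda=\lambda_{k+1}$ and $\Lambda=1+\lambda L$. For $0<\tau\le\lambda$ let
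\[
G_\tau(y)=\tau F(y)+\tfrac12\|y-z\|^2\,,\qquad\text{so that}\qquad I\preceq\nabla^2G_\tau\preceq\Lambda I\,.
\]
The quadratic term turns \eqref{eq:regular} into self-concordance; observations of this kind appear in \cite{ST19}. For self-concordance, unlike quasi-self-concordance, a bound in a single direction is all that Newton's method needs. The region of fast convergence is small, and we stay inside it by following the minimizer of $G_\tau$ as $\tau$ grows, in the spirit of \cite{NN94,DN18}.

We use the following standard fact \cite[Theorem 4.1.14]{Nes04}. Let $f$ be a $C^3$ function on a Euclidean space, with positive definite Hessian and $|\nabla^3f[h]^3|\le2(\nabla^2f[h]^2)^{3/2}$. Let $\nu=\langle\nabla f,(\nabla^2f)^{-1}\nabla f\rangle^{1/2}$ be its Newton decrement at some point. If $\nu<1$, then the decrement after one Newton step is at most $\nu^2/(1-\nu)^2$.

\begin{lemma}\label{lem:newton}
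Let $F$ be as in Theorem~\ref{thm:engine}, and assume that $\gamma\lambda\le\alpha$. If $\|\nabla G_\tau(y)\|\le\frac1{2\alpha}$, then line 7 divides $\|\nabla G_\tau(y)\|$ by at least $8\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:regular} and $\gamma\tau\le\alpha$,
\[
\big|\nabla^3G_\tau[h]^3\big|\le\alpha\|h\|\,\nabla^2G_\tau[h]^2\le\alpha\big(\nabla^2G_\tau[h]^2\big)^{3/2}\,.
\]
So the fact above applies to $f=\frac{\alpha^2}4G_\tau$. The decrement of $f$ satisfies
\[
\frac\alpha{2\sqrt\Lambda}\,\|\nabla G_\tau\|\le\nu\le\frac\alpha2\,\|\nabla G_\tau\|\,.
\]
Initially $\nu\le\frac14$, so every Newton step at least halves $\nu$. After $i$ steps the gradient norm is at most $2^{-i}\sqrt\Lambda$ times its initial value, and line 7 takes $2^i\ge8\Lambda^{3/2}$.
\end{proof}

\begin{lemma}\label{lem:homotopy}
Under the same assumptions the inner loop ends at a point $y$ with $\|\nabla G_\lambda(y)\|\le r/2$, where $r=\|y-z\|$. It makes $O\big((1+\alpha r)\log^2(2+\lambda L+\alpha r)\big)$ Newton steps.
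\end{lemma}

\begin{proof}
Call one execution of line 7 a {\em stage}. We first check that every stage starts with $\|\nabla G_\tau(y)\|\le\frac1{2\alpha}$. For the first stage this is the choice of $\tau$ in line 5. By Lemma~\ref{lem:newton}, a stage that starts in this way ends with $\|\nabla G_\tau(y)\|\le\frac1{16\alpha}$. Line 9 then replaces $\tau$ by $(1+\theta)\tau$, where $0\le\theta\le\frac1{4(1+\alpha\|y-z\|)}$. We have
\[
\nabla G_{(1+\theta)\tau}(y)=(1+\theta)\nabla G_\tau(y)-\theta(y-z)\,,
\]
and the norm of this vector is at most $\frac5{64\alpha}+\frac1{4\alpha}\le\frac1{2\alpha}$.

Next we show that $\tau$ grows quickly. Let $y(\tau)$ be the minimizer of $G_\tau$, and let $D(\tau)=\|y(\tau)-z\|$. For $\tau<\tau'$, add the inequalities expressing that $y(\tau)$ minimizes $G_\tau/\tau$ and that $y(\tau')$ minimizes $G_{\tau'}/\tau'$. This gives $(\frac1\tau-\frac1{\tau'})(D(\tau)^2-D(\tau')^2)\le0$, so $D$ is nondecreasing. By strong convexity every stage ends with $\|y-y(\tau)\|\le\frac1{16\alpha}$, and hence with $\|y-z\|\le D(\lambda)+\frac1{16\alpha}$. In particular the loop terminates. Applying the same estimate to the last stage gives $D(\lambda)\le r+\frac1{16\alpha}$. So line 9 either sets $\tau=\lambda$ or multiplies $\tau$ by at least $1+\frac1{5(1+\alpha r)}$.

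We turn to the accuracy. Let $g=\|\nabla G_\lambda(z)\|=\lambda\|\nabla F(z)\|$. The last stage starts with a gradient of norm at most $g$. This is clear if it is the only stage, and otherwise $g>\frac1{2\alpha}$. By Lemma~\ref{lem:newton} the output satisfies $\|\nabla G_\lambda(y)\|\le g/(8\Lambda)$. Since $\nabla G_\lambda$ is $\Lambda$-Lipschitz, $g\le g/8+\Lambda r$. Thus $g\le\frac87\Lambda r$ and $\|\nabla G_\lambda(y)\|\le r/7$.

Finally, the ratio of $\lambda$ to the initial value of $\tau$ is $\max\{1,2\alpha g\}\le1+3\alpha\Lambda r$. The number of stages is therefore $O((1+\alpha r)\log(2+\alpha\Lambda r))$, and each stage makes $O(\log(1+\Lambda))$ Newton steps.
\end{proof}

Since $\nabla G_\lambda(y)=y-\tilde{x}_k+\lambda_{k+1}\nabla F(y)$, the first claim of Lemma~\ref{lem:homotopy} is exactly \eqref{eq:implicit}. This completes the proof of Theorem~\ref{thm:engine}.

\end{document}
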